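# $\aleph_1$-categoricity of infinitary sentences is absolute

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove in $ZFC$ that every $\aleph_1$-categorical complete sentence of $L_{\omega_1,\omega}$ is $\omega$-stable, and that the $\aleph_1$-categoricity of a sentence of $L_{\omega_1,\omega}$ is absolute.

## Introduction

Recall that a sentence of $L_{\omega_1,\omega}$ is *$\aleph_1$-categorical* if it has exactly one model of size $\aleph_1$ up to isomorphism, and *complete* if it is a Scott sentence of a countably infinite structure. After a definitional expansion, the models of a complete sentence are exactly the atomic models of a countable complete first order theory (see [Ba1, Chapter 6]). The sentence is *$\omega$-stable* if, for a countable atomic model $M$, there are only countably many types over $M$ of finite tuples $b$ such that $M\cup b$ is atomic.

For first order theories, $\aleph_1$-categoricity implies $\omega$-stability by Morley's work, and it is absolute by the Baldwin–Lachlan theorem. Whether $ZFC$ proves the corresponding statements for $L_{\omega_1,\omega}$ is a long-standing problem (see [Ba1], [Ba2] and [BLS2]). The classical result, which builds on work of Keisler, needs an additional hypothesis:

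**Theorem [Sh:87]:** If $2^{\aleph_0}<2^{\aleph_1}$, then every $\aleph_1$-categorical complete sentence is $\omega$-stable.

If the quantifier "there are uncountably many" is allowed, then an example of Shelah shows that the implication fails under $MA+\neg CH$, and that $\aleph_1$-categoricity is not absolute (see [Ba1, Chapter 17]). For $L_{\omega_1,\omega}$, several weak forms of $\omega$-stability were derived in $ZFC$ in [BLS1], [LS] and [BLS3]. The closest earlier result that we know of replaces the cardinal arithmetic by a large model:

**Theorem [BLS2]:** An $\aleph_1$-categorical complete sentence with a model of size $\beth_1^+$ is $\omega$-stable.

We shall prove the implication with no additional hypothesis, and obtain absoluteness as well.

The method has parallels with the treatment of maximal independent sets in [HwSh]. There, a chain of length $\omega_1$ is assembled from approximations which carry coherent enumerations of their predecessors, and a definable chain is ruled out by putting isomorphic copies of one condition side by side. Our construction has finite analogues of both devices, with the coherence supplied by Velleman's $\omega$-morass. Our models are built by repeatedly copying a finite condition over an initial segment. The copies can be placed so that the joint type of two pieces is settled as soon as the enumerations distinguish the ordinals at which the pieces branch apart. Pressing down then allows us to compare any two such models.

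Pseudo-closure and the exchange property used below come from [BLS1]. Claim 7 is a variant of results of [BLS1] and [BLS3], for which we give a direct proof. Duplicating independent elements one at a time, as in Claim 16, is the technique used for Borel models in [BL]. The implication (2)$\Rightarrow$(1) of Theorem 5 is the usual Baldwin–Lachlan argument (compare [Ba2]).

## The main result

We fix a complete theory $T$ in a countable language with a countably infinite atomic model $\mathfrak C$. We call $T$ *categorical* if it has exactly one atomic model of size $\aleph_1$. Unless stated otherwise, elements and tuples are taken from $\mathfrak C$, and $A,B,C,R$ denote finite sets. Finite sets are treated as tuples when convenient, juxtaposition denotes union, and "fixes" means "fixes pointwise". We write $b\equiv_B b'$ for $tp(b/B)=tp(b'/B)$.

Two standard facts will be used freely. Every finite elementary map between countable atomic models extends to an isomorphism, and every countable atomic set embeds elementarily into $\mathfrak C$.

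**Definition 1:** a. $pcl(B)$ is the intersection of all $M\prec\mathfrak C$ containing $B$. For infinite $X$, $pcl(X)$ is the union of $pcl(B)$ over finite $B\subseteq X$.

b. A finite set $L$ is *independent over* $B$ if $e\notin pcl(B\cup(L\setminus\{e\}))$ for every $e\in L$.

Whether $a\in pcl(B)$ depends only on $tp(aB)$, so these notions make sense in every atomic model.

**Observation 2:** a. $pcl$ is a closure operator, and elementary submodels of an atomic model are closed in it.

b. If $a\notin pcl(B)$, then for every $C$ there is an automorphism $\sigma$ fixing $B$ such that $\sigma a\notin pcl(BC)$.

c. Let $B\subseteq M\prec\mathfrak C$ and $M\ne\mathfrak C$. There is a continuous elementary chain $(M_\delta:\delta<\omega_1)$ such that each pair $(M_{\delta+1},M_\delta)$ is isomorphic to $(\mathfrak C,M)$ over $B$.

d. Suppose that $T$ is categorical. Let $N$ be an atomic model of size $\aleph_1$, written as a continuous increasing union of countable sets $N_\delta$. For every proper $M\prec\mathfrak C$ there are $\delta<\omega_1$ and an elementary $j:\mathfrak C\to N$ with $j[M]=N_\delta$.

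**Proof:** Clause (a) follows from the definition and the Löwenheim–Skolem theorem. For (b), take $M\prec \mathfrak C$ containing $B$ and omitting $a$, and let $\sigma^{-1}$ move $C$ into $M$. Clause (c) holds because all countable atomic models containing $B$ are isomorphic over $B$. For (d), an isomorphism from the union of the chain in (c) onto $N$ maps $M_\delta$ onto $N_\delta$ for club many $\delta$. $\square$

**Definition 3:** a. A *triple* is $(B,a,b)$, where $b$ is a finite tuple, $a$ is an entry of $b$ and $a\notin pcl(B)$. An *extension* of it is a triple $(B',a,b)$ with $B\subseteq B'$. If $b',b_1,\dots$ are conjugates of $b$, then $a',a_1,\dots$ denote their entries corresponding to $a$.

b. The triple is *tight* if for every $C\supseteq B$ and $e\in pcl(Cb)\setminus pcl(C)$ we have $a\in pcl(Ce)$.

c. The triple is *stationary* if $b_1\equiv_C b_2$ whenever $C\supseteq B$, $b_1\equiv_B b_2\equiv_B b$ and $a_1,a_2\notin pcl(C)$.

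d. An element $a$ is *minimal over* $C$ if $(B,a,b)$ is tight for some $B\subseteq C$ and some $b$.

Tightness and stationarity pass to extensions, and are not affected by adding elements of $B$ to $b$.

**Claim 4:** a. The operator $X\mapsto pcl(CX)$ induces a pregeometry on the elements minimal over $C$. In particular, if $a_0,\dots,a_{s-1}$ are minimal over $C$ and $a_t\notin pcl(Ca_0\dots a_{t-1})$ for all $t$, then they are independent over $C$.

b. Let $L$ be independent over $C$. For $t<s$ let $(B_t,a_t,b_t)$ be tight, where the $a_t$ are distinct members of $L$ and $B_t\subseteq Cb_0\dots b_{t-1}$. Then $L\setminus\{a_t:t<s\}$ is independent over $Cb_0\dots b_{s-1}$.

**Proof:** a. The exchange property is a special case of tightness.

b. By induction it suffices to treat $s=1$. Let $e\in L\setminus\{a_0\}$ and $C'=C\cup(L\setminus\{e,a_0\})$. Then $e\notin pcl(C')$ and $a_0\notin pcl(C'e)$, so $e\notin pcl(C'b_0)$ by tightness. $\square$

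**Theorem 5:** The following are equivalent, and they imply $\omega$-stability:

1. $T$ is categorical.
2. The following three statements hold:

   a. $pcl(\emptyset)\neq\mathfrak C$.

   b. Every triple has a stationary extension.

   c. If $M\prec\mathfrak C$ is proper, $B\subseteq M$ and $a\notin pcl(B)$, then $tp(a/B)$ is realized in $\mathfrak C\setminus M$.

**Corollary 6:** Let $W_1\subseteq W_2$ be transitive models of $ZFC$ with the same ordinals, and let $\varphi$ be a sentence of $L_{\omega_1,\omega}$ in $W_1$. Then $\varphi$ is $\aleph_1$-categorical in $W_1$ iff it is $\aleph_1$-categorical in $W_2$.

Most of the work goes into the next four claims, in each of which $T$ is assumed to be categorical.

**Claim 7:** Every triple has a tight extension.

**Claim 8:** Every tight triple $(R,a,b)$ has an extension $(B,a,b)$ for which the set
$$\{tp(bb'/R): b'\equiv_B b,\ a'\notin pcl(Bb)\}$$
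is finite.

**Claim 9:** Every triple has a stationary extension.

**Claim 10:** The class of atomic models of $T$ is $\omega$-stable.

All four proofs use the same way of building models, which we describe first. It rests on the existence in $ZFC$ of a simplified $(\omega,1)$-morass. We state this in the language of construction schemes ([To], [CGT]).

**Fact 11 ([Ve]):** There are natural numbers $r_n<m_n$, with $m_0=1$ and $m_{n+1}=2m_n-r_n$, and families $\mathcal F_n\subseteq[\omega_1]^{m_n}$ such that:

a. Every finite subset of $\omega_1$ is contained in a member of $\mathcal F=\bigcup_n\mathcal F_n$.

b. If $E,F\in\mathcal F_n$, then $E\cap F$ is an initial segment of both.

c. Every $F\in\mathcal F_{n+1}$ is the union of two *halves* $F^0,F^1\in\mathcal F_n$, where $|F^0\cap F^1|=r_n$ and $F^0\cap F^1<F^0\setminus F^1<F^1\setminus F^0$.

The positions of the halves inside $F$ are given by maps $\iota_n^0,\iota_n^1:m_n\to m_{n+1}$. Here $\iota_n^0$ is the identity, while $\iota_n^1(x)=x$ for $x<r_n$ and $\iota_n^1(x)=x+m_n-r_n$ otherwise. Note that

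$$\iota_n^\epsilon(x)=\iota_n^{\epsilon'}(y)\ \text{ implies }\ x=y,\ \text{ and also }\ x<r_n\ \text{ if }\ \epsilon\neq\epsilon'.\tag{1}$$

A *path* from $k$ to $n$ is a function $s:[k,n)\to2$, and $\iota_s:m_k\to m_n$ is the corresponding composition. If $E\in\mathcal F_k$, $F\in\mathcal F_n$ and $E\subseteq F$, then $E$ is obtained from $F$ by repeatedly taking halves. Indeed, some member of $\mathcal F_k$ so obtained contains $\max E$, and it equals $E$ by (b). We say that the resulting path *leads from $E$ to $F$*.

It follows that $\mathcal F_0$ consists of all singletons, and that every $E\in\mathcal F_k$ is contained in a member of $\mathcal F_n$ for each $n\geq k$. Also, if $s,t$ are paths from $k$ to $n$, then by (b) the ranges of $\iota_s$ and $\iota_t$ meet in an initial segment of both.

**Definition 12:** a. A *condition* $p$ of length $m$ consists of finite sets $A^0\subseteq\dots\subseteq A^m$ and, for $i<m$, finite sets $K^i$ of pairs $(X,c)$ with $X\cup\{c\}\subseteq A^{i+1}$. We require that for each $i<m$ there is a *witness at $i$*. This is a model $M\prec\mathfrak C$ such that $A^i\subseteq M$ and $c\notin pcl(MX)$ for all $(X,c)\in K^i$.

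b. An *extension* of $p$ is a condition of the same length obtained by enlarging the sets $A^i$ and $K^i$.

c. $p$ is *simple* if each $K^i$ has the form $\{(\emptyset,a_i)\}$. The $a_i$ are the *labels* of $p$, and the requirement in (a) just says that $a_i\notin pcl(A^i)$. A simple condition is *tight* (*stationary*) if all the triples $(A^i,a_i,A^{i+1})$ are.

d. Let $p$ have length $m=m_n$, let $r=r_n$, and let $\sigma$ be an automorphism fixing $A^r$. Then $p*\sigma$ is the system of length $m_{n+1}$ which begins with $p$ and continues as follows. At the index $z+m-r$ it has the set $A^m\cup\sigma[A^z]$ (for $r\le z\le m$) and the set of pairs $\sigma[K^z]$ (for $r\leq z<m$).

**Claim 13:** Let $p$ be a condition of length $m$.

a. Witnesses can be chosen to form a chain $M^0\prec\dots\prec M^{m-1}\prec M^m=\mathfrak C$.

b. If $m=m_n$, then $p*\sigma$ is a condition for some $\sigma$.

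c. If $p$ is simple and every triple has a tight (stationary) extension, then $p$ has a tight (stationary) extension.

**Proof:** a. Given $M^{i+1}$, let $M^i$ be the image of a witness at $i$ under an isomorphism $\mathfrak C\to M^{i+1}$ fixing $A^{i+1}$.

b. Take a chain as in (a), and choose $\sigma$ fixing $A^{r_n}$ with $\sigma^{-1}[A^m]\subseteq M^{r_n}$. The models $\sigma[M^z]$, for $r_n\le z<m$, are witnesses at the new indices.

c. Treat $i=m-1,\dots,0$ in turn. Take a chain as in (a) for the current condition, and a tight (stationary) extension $(B,a_i,A^{i+1})$ of $(A^i,a_i,A^{i+1})$. Conjugating over $A^{i+1}$, we may assume that $B\subseteq M^{i+1}$. Add $B$ to $A^l$ for all $l\geq i$. For $l>i$ the model $M^l$ is still a witness, so the triples already treated keep their property. $\square$

**Definition 14:** A *plan* is a sequence $(p_n,\sigma_n:n<\omega)$ such that:

a. $p_n=(A_n^i,K_n^i)_i$ is a condition of length $m_n$, and $p_0$ is simple.

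b. $p_n*\sigma_n$ is a condition and $p_{n+1}$ extends it.

c. Let $i\le m_{n+1}$, and let $\psi(y,\bar x)$ be among the first $n$ formulas in a fixed list of all formulas. If $\bar c$ is from the $i$th set of $p_n*\sigma_n$ and $\psi(y,\bar c)$ has a solution, then it has one in $A^i_{n+1}$.

Clause (c) can be met in an extension of any given extension of $p_n*\sigma_n$, without changing the sets $K^i$, by taking solutions from a chain of witnesses. It is preserved by further extensions.

We write $A_n$ for $A_n^{m_n}$. For a path $s$ from $k$ to $n$, let $\pi_s$ be the composition which at step $l$ applies the identity if $s(l)=0$ and $\sigma_l$ if $s(l)=1$. Then $\pi_s$ fixes $A_k^0$, maps $A_k^{i+1}$ into $A_n^{\iota_s(i)+1}$, and maps $K_k^i$ into $K_n^{\iota_s(i)}$. Moreover, for paths $s,t$ from $k$ to $n$ and $i\le m_k$,

$$\iota_s\restriction i=\iota_t\restriction i\quad\text{implies}\quad\pi_s\restriction A_k^i=\pi_t\restriction A_k^i.\tag{2}$$

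This follows from (1) by induction on $n$. Indeed, if the last steps of the paths differ, then the image of $A_k^i$ before that step lies in $A_{n-1}^{r_{n-1}}$, which $\sigma_{n-1}$ fixes.

**Claim 15:** Every plan yields an atomic model $N$ of size $\aleph_1$, a continuous chain $(N_\delta:\delta<\omega_1)$ of countable elementary submodels with union $N$, and elementary maps $g_F:A_n\to N$ for $F\in\mathcal F_n$, such that:

a. $g_E=g_F\circ\pi_s$ on the domain of $g_E$ whenever $s$ leads from $E$ to $F$.

b. $N_\delta$ is the directed union of the sets $g_F[A_n^{|F\cap\delta|}]$.

c. If $\delta\in F\in\mathcal F_n$ and $(X,c)\in K_n^{|F\cap\delta|}$, then $g_F(c)\notin pcl(N_\delta\cup g_F[X])$.

d. Given a finite $Y\subseteq N$ and $\delta<\omega_1$, for all large $n$ there is $F\in\mathcal F_{n+1}$ containing $\delta$ with the following property. The image under $g_F$ of the last set of $p_n*\sigma_n$ contains $Y$, and the image of its $|F\cap\delta|$th set contains $Y\cap N_\delta$.

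**Proof:** By (2), the maps $\pi_s$ form a commuting system of elementary maps indexed by the directed set $(\mathcal F,\subseteq)$. By compactness, its direct limit is realized as an atomic subset $N$ of some model of $T$. This gives the maps $g_F$ and clause (a).

Define $N_\delta$ by (b). The sets in (b) increase with $F$, and the chain is continuous since each $F$ is finite. By (2), $g_F\restriction A_n^{|F\cap\delta|}$ depends only on $n$ and $F\cap\delta$, so $N_\delta$ is countable.

Clause (c) holds because the image of $(X,c)$ is present at the position of $\delta$ in every larger member of $\mathcal F$. In particular, the image of the label of $p_0$ under $g_{\{\delta\}}$ lies in $N_{\delta+1}\setminus N_\delta$, so $|N|=\aleph_1$.

For (d), take a large enough $E\in\mathcal F_n$ containing $\delta$, and then $F\in\mathcal F_{n+1}$ containing $E$. Finally, (d) and Definition 14(c) give the Tarski–Vaught test for $N$ and for each $N_\delta$. $\square$

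**Proof of Claim 7:** Suppose that $(B,a,b)$ has no tight extension. Then for every $B'\supseteq B$ with $a\notin pcl(B')$, there are $C\supseteq B'$ and $e\in pcl(Cb)\setminus pcl(C)$ with $a\notin pcl(Ce)$.

Build an increasing sequence of finite sets, starting from $B$ and keeping $a$ outside their pseudo-closures. At step $n$, add such $C$ and $e$, add a Tarski–Vaught witness according to some bookkeeping, and add the $n$th element of $\mathfrak C$ if possible. The union is a model $M\prec\mathfrak C$ omitting $a$ such that:

(i) $a\in pcl(Me)$ for every $e\in\mathfrak C\setminus M$.

(ii) Every finite subset of $M$ is contained in some $C\subseteq M$ for which there is $e\in M$ with $e\in pcl(Cb)\setminus pcl(C)$.

Say that a condition of length $m$ *settles* $(i,c,d)$, where $i<m$ and $c\in d\subseteq A^m$, if there are $e\in pcl(A^id)$ and $l\geq i$ with $(\emptyset,e)\in K^i$ and $(\{e\},c)\in K^l$. This is preserved by extensions. Build a plan as follows. After forming $p_n*\sigma_n$, go through the finitely many $(i,c,d)$ with $d$ contained in its last set. Each time, extend the current condition to one that settles $(i,c,d)$, if there is such an extension. Then meet Definition 14(c).

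Let $N$ be the resulting model, and take $j$ and $\delta$ as in Observation 2(d). Choose $F=\{\gamma_0<\dots<\gamma_{m-1}\}\in\mathcal F_{n+1}$ as in Claim 15(d) for $j(b)$ and $\delta$. Say $\delta=\gamma_i$, $g_F(c)=j(a)$ and $g_F[d]=j(b)$. Let $q=(A^t,K^t)_t$ be the current condition when $(i,c,d)$ was considered.

We show that an extension of $q$ settles $(i,c,d)$. Take $\beta>\max F$ and an isomorphism $N_\beta\to\mathfrak C$ extending $g_F^{-1}$. Let $M^t$ be the image of $N_{\gamma_t}$, and let $M^m=\mathfrak C$. By Claim 15 this is a chain of witnesses for $q$. As $c\notin M^i$, there is $l\geq i$ with $c\in M^{l+1}\setminus M^l$. By (ii), there are $C$ and $e$ with $A^i\subseteq C\subseteq M^i$, $e\in M^i$ and $e\in pcl(Cd)\setminus pcl(C)$.

Add $C$ to $A^t$ for $t\geq i$, add $e$ for $t>i$, and add $c$ for $t>l$. Add $(\emptyset,e)$ to $K^i$ and $(\{e\},c)$ to $K^l$. For $t\neq i$, the model $M^t$ is still a witness. At $i$, any elementary submodel of $M^i$ containing $C$ and omitting $e$ is a witness. This is the required extension.

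Hence $p_{n+1}$ settles $(i,c,d)$. By Claim 15(c), there is $e\in pcl(N_\delta\cup j(b))\setminus N_\delta$ with $j(a)\notin pcl(N_\delta e)$. But $e\in j[\mathfrak C]$ by Observation 2(a), and this contradicts (i). $\square$

For Claim 8 the automorphisms $\sigma_n$ have to be chosen more carefully. Fix a tight triple $(R,a,b)$, and let $p_0$ be the tight condition with sets $R\subseteq Rb$ and label $a$. Suppose that a plan starting with $p_0$ has been built up to $p_n$, and that $p_0,\dots,p_n$ are tight.

A *cell* of $p_n$ is a set $u=\pi_s[A_k^i]$, where $s$ is a path from some $k\le n$ to $n$ and $i\le m_k$, taken together with its *support* $supp(u)=\{\iota_s(0),\dots,\iota_s(i-1)\}$. For $x<m_n$, let $b_x=\pi_s(b)$, where $s$ is a path from $0$ to $n$ with $\iota_s(0)=x$. This is well defined by (2), and $Rb_x$ is a cell with support $\{x\}$.

**Claim 16:** In this situation there is $\sigma$ such that $p_n*\sigma$ is a condition and:

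a. If $u,v$ are cells with $supp(u)\cap supp(v)\subseteq r_n$, then $tp(u,\sigma v)=tp(u,v)$.

b. If $(R,a,b)$ is a counterexample to Claim 8 and $\Sigma$ is a given finite set of types, then also $tp(R,b_x,\sigma b_x)\notin\Sigma$ whenever $r_n\le x<m_n$.

**Proof:** We drop the subscript $n$, and let $a_z$ $(z<m)$ be the labels of $p_n$. They are conjugates of $a$ over $R$, so they are minimal over $A^0$. By Claim 4(a) they are independent over $A^0$.

We first check that the cells whose support has a given maximum $z$ are linearly ordered by inclusion. Consider two of them, coming from levels $k\le k'$. Following its path up to level $k'$, we see that the first is contained in a cell from level $k'$ whose support has maximum $z$. Two such cells from level $k'$ have the same support by Fact 11(b), so they are equal by (2).

For $z\neq x$, let $c(x,z)$ be the largest cell whose support omits $x$ and has maximum $z$. Let
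$$A(x)=A^0\cup\bigcup_{z\neq x}c(x,z).$$
This set contains every cell whose support omits $x$, and $c(x,z)=A^{z+1}$ for $z<x$. If $c(x,z)=\pi_s[A_k^{i+1}]$, then $(\pi_s[A_k^i],a_z,c(x,z))$ is tight, because $p_k$ is tight. Its base $\pi_s[A_k^i]$ is contained in $A^0$ or in some $c(x,z')$ with $z'<z$.

We define automorphisms $\rho_m=id,\rho_{m-1},\dots,\rho_r$ such that $\rho_x$ fixes $A^x$, and such that the listed elements of
$$L_x=\{a_z:z<m\}\cup\{\rho_xa_z:x\le z<m\}$$
are distinct and independent over $A^0$. Given $\rho_{x+1}$, let
$$D_x=A(x)\cup\rho_{x+1}[A(x)].$$
This is the union of $A^0$, the sets $c(x,z)$ for $z\neq x$, and the sets $\rho_{x+1}[c(x,z)]$ for $z>x$. Taken in this order, with $z$ increasing in each group, the associated triples satisfy the hypothesis of Claim 4(b). Their distinguished elements are the members of $L_{x+1}\setminus\{a_x\}$. Therefore $a_x\notin pcl(D_x)$.

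By Observation 2(b), there is an automorphism $\tau_x$ fixing $D_x$ with $\tau_xa_x\notin pcl(D_xb_x)$. Under the hypothesis of (b), such automorphisms give infinitely many types $tp(b_x,\tau_xb_x/R)$, so we may also require that $tp(R,b_x,\tau_xb_x)\notin\Sigma$. Let $\rho_x=\tau_x\rho_{x+1}$. It fixes $A^x$, and $L_x=L_{x+1}\cup\{\tau_xa_x\}$ is independent by Claim 4(a).

Let $\sigma=\rho_r$. For $r\le z<m$, apply Claim 4(b) to $L_r$, using all the triples $(A^y,a_y,A^{y+1})$, followed by the $\sigma$-images of those with $r\le y<z$. This gives $\sigma a_z\notin pcl(A^m\cup\sigma[A^z])$. Thus $p_n*\sigma$ is a condition.

For $y<x$, the map $\tau_y$ fixes $\rho_{y+1}b_x$, since $b_x\subseteq A(y)$. Hence $\sigma b_x=\tau_xb_x$, and (b) follows.

For (a), it suffices to show that $tp(u,\rho_xv)=tp(u,\rho_{x+1}v)$ for each $x\geq r$. If $x\notin supp(v)$, then $\tau_x$ fixes $\rho_{x+1}v$. Otherwise $x\notin supp(u)$, and $\tau_x$ fixes $u$. $\square$

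**Proof of Claim 8:** Suppose that $(R,a,b)$ is a counterexample. We shall build two atomic models of size $\aleph_1$ such that the second has no elementary embedding into the first.

Call a plan *continuous* if it starts with the above $p_0$, all its conditions are tight, and every $\sigma_n$ satisfies Claim 16(a). By Claims 7, 13 and 16, such a plan can always be continued by one more step.

For $\delta<\omega_1$, let $pos_n(\delta)=|F\cap\delta|$, where $\delta\in F\in\mathcal F_n$. By Fact 11(b) this does not depend on $F$. For $\delta\neq\delta'$, let $\Delta(\delta,\delta')$ be the least $n$ with $pos_{n+1}(\delta)\neq pos_{n+1}(\delta')$. It exists because some member of $\mathcal F$ contains both ordinals. By (1), the positions differ at all later levels as well.

*Subclaim:* Consider a continuous plan. Let $\delta\in E\in\mathcal F_k$ and $\delta'\in E'\in\mathcal F_k$, where $\delta\neq\delta'$ and $E\cap\delta=E'\cap\delta'$. Let $n=\Delta(\delta,\delta')$. Then the type of $(g_E[A_k],g_{E'}[A_k])$ is realized in $A_{n+1}$.

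*Proof:* Let $i=|E\cap\delta|$. As $pos_k(\delta)=pos_k(\delta')=i$, we have $n\geq k$. Choose $F\in\mathcal F_l$ containing $E\cup E'$, so $l>n$, and fix paths leading from $E$ and from $E'$ to $F$. For $k\le h\le l$, let $u_h$ and $v_h$ be the images of $A_k$ under these paths, stopped at level $h$. They are cells of $p_h$, with supports $pos_h[E]$ and $pos_h[E']$. The type in question is $tp(u_l,v_l)$. So it is enough to prove that
$$tp(u_{h+1},v_{h+1})=tp(u_h,v_h)\quad\text{for } n<h<l.$$

This is clear if the two paths take the same value at $h$, so assume that they do not. At every level, the first $i$ elements of the two supports coincide. By (1), at level $h$ these elements are below $r_h$. The next elements of the supports are $pos_h(\delta)$ and $pos_h(\delta')$, which differ. Since the supports meet in an initial segment of both, we get $supp(u_h)\cap supp(v_h)\subseteq r_h$. Claim 16(a) now applies, and the subclaim is proved.

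Let $N$ be the model of some continuous plan, with sets $A_n$ and maps $g_F$. Let $\Sigma_n$ be the set of types of tuples from $A_{n+1}$ of length $|R|+2|b|$. This set is finite and closed under permutations of the variables. Build a second continuous plan, in which the $n$th automorphism $\sigma_n^*$ satisfies Claim 16(b) for $\Sigma_n$. Let $N^*$ be its model and $g_F^*$ its maps. Put $R^*=g^*_{\{\delta\}}(R)$, which does not depend on $\delta$, and $b^*_\delta=g^*_{\{\delta\}}(b)$.

Let $\delta\neq\delta'$ and $n=\Delta(\delta,\delta')$. Apply the proof of the subclaim to the second plan, with $E=\{\delta\}$ and $E'=\{\delta'\}$. The two ordinals have the same position $x$ at level $n$, and different positions at level $n+1$. So the paths take different values at $n$, and $x\geq r_n$. Thus, up to interchanging $\delta$ and $\delta'$, the type of $(R^*,b^*_\delta,b^*_{\delta'})$ is that of $(R,b_x,\sigma_n^*b_x)$. Consequently,
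$$tp(R^*,b^*_\delta,b^*_{\delta'})\notin\Sigma_{\Delta(\delta,\delta')}\quad\text{for all }\delta\neq\delta'.\tag{3}$$

Suppose that $f:N^*\to N$ is elementary. For each $\delta$, choose $k_\delta$ and $E_\delta\in\mathcal F_{k_\delta}$ such that $\delta\in E_\delta$ and $f(R^*b^*_\delta)\subseteq g_{E_\delta}[A_{k_\delta}]$. By Fodor's lemma, there are $\delta\neq\delta'$ with $k_\delta=k_{\delta'}$ and $E_\delta\cap\delta=E_{\delta'}\cap\delta'$. By the subclaim, the type of $f(R^*,b^*_\delta,b^*_{\delta'})$ belongs to $\Sigma_{\Delta(\delta,\delta')}$, contrary to (3). Hence $N^*\not\cong N$, which contradicts categoricity. $\square$

**Proof of Claim 9:** By Claim 7, it is enough to treat a tight triple $(B_0,a,b)$. We may replace it by a conjugate at any point.

*Step I: Two independent copies of $b$ with the same type over a model.* Choose finite sets $B_0\subseteq B_1\subseteq\dots$ with $a\notin pcl(B_n)$, whose union is a model $M$, such that each set
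$$\Gamma_n=\{tp(b'/B_nb):b'\equiv_{B_{n+1}}b,\ a'\notin pcl(B_{n+1}b)\}$$
is finite. This is done by applying Claim 8 to $(B_n,a,b)$ and then adding a Tarski–Vaught witness. Each $\Gamma_n$ is nonempty by Observation 2(b), and restriction maps $\Gamma_{n+1}$ into $\Gamma_n$.

By König's lemma, there is a tuple $b'$ in some model of $T$ whose type over $B_nb$ is in $\Gamma_n$ for all $n$. The set $Mbb'$ is atomic, so we may assume that it lies in $\mathfrak C$. We have
$$b\equiv_Mb',\qquad a\notin M,\qquad a'\notin pcl(Mb).$$

*Step II: A finite reason for the equality of types.* We shall find, after conjugating $B_0bb'$, a set $B\supseteq B_0$ over which $a,a'$ are independent, such that:

$(\dagger)$ If $C\supseteq B$ and $a,a'$ are independent over $C$, then $b\equiv_Cb'$.

Build a plan of simple conditions as follows. After forming $p_n*\sigma_n$, go through all $(i,d,d')$, where $i<m_{n+1}$ and $d,d'$ are tuples of length $|b|$ from its last set. For each of them, first extend the current condition to a tight condition $q$. Then, if $q$ has a simple extension in which $d$ and $d'$ have different types over the $i$th set, pass to such an extension. At the end, meet Definition 14(c).

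Let $N$ be the resulting model. Apply Observation 2(d) to $M$ and $N$, and Claim 15(d) to $j(B_0bb')$ and $\delta$. Let $i=|F\cap\delta|$, and rename $g_F^{-1}j(B_0bb')$ as $B_0bb'$. Let $q$ be the tight condition obtained when $(i,b,b')$ was considered. Denote its sets by $A^0,\dots,A^m$ and its labels by $e_0,\dots,e_{m-1}$, and let $B=A^i$. Then $B_0\subseteq B$ and $bb'\subseteq A^m$, and $a,a'$ are independent over $B$. The tuples $g_F(b)$ and $g_F(b')$ have the same type over $N_\delta$. Hence no simple extension of $q$ distinguishes $b$ from $b'$ over its $i$th set.

Let $C$ be as in $(\dagger)$, and let $L=\{e_l:i\le l<m\}$. This set is independent over $B$. We have $a\in pcl(BL)$, for otherwise $L\cup\{a\}$ would be independent over $B$, and Claim 4(b) would give $a\notin pcl(A^m)$. Likewise $a'\in pcl(BL)$. So there is $J\subseteq L$ of size $|L|-2$ such that $J\cup\{a,a'\}$ is a basis of $L\cup\{a,a'\}$ over $B$.

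By Claim 4(b), $J$ is independent over $Bbb'$. Conjugating $C$ over $Bbb'$, we may assume that $J$ is independent over $Cbb'$. To see this, apply Claim 13(a) to the simple condition which starts from $Bbb'$ and adds the members of $J$ one at a time as labels, and move $C$ into the first witness. This conjugation affects neither the hypothesis nor the conclusion of $(\dagger)$.

Now $J\cup\{a,a'\}$ is independent over $C$ and contained in $pcl(CL)$. By counting dimensions, $L$ is independent over $C$. By Claim 4(b), $e_l\notin pcl(CA^l)$ for all $l\geq i$. So adding $C$ to $A^l$ for all $l\geq i$ gives a simple extension of $q$, and therefore $b\equiv_Cb'$. This proves $(\dagger)$.

*Step III: The triple $(Bb,a',b')$ is stationary.* It is a triple by Claim 4(b). Let $C\supseteq Bb$, and let $b_1,b_2$ realize $tp(b'/Bb)$ with $a_1,a_2\notin pcl(C)$. Replacing $b_2$ by a conjugate over $C$, we may assume that $a_2\notin pcl(Cb_1)$. Then $a,a_1,a_2$ are independent over $B$, so $a\notin pcl(Bb_1b_2)$ by Claim 4(b).

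Choose $b^*\equiv_{Bb_1b_2}b$ with $a^*\notin pcl(Cb_1b_2)$. For $l=1,2$ we have $b^*b_l\equiv_Bbb'$, and $a^*,a_l$ are independent over $C$. Since $(\dagger)$ depends only on $tp(bb'/B)$, we get $b_1\equiv_Cb^*\equiv_Cb_2$.

Finally, $b'\equiv_{B_0}b$, so a conjugate of $(Bb,a',b')$ over $B_0$ is a stationary extension of $(B_0,a,b)$. $\square$

**Proof of Claim 10:** By Claims 9 and 13, there is a plan all of whose conditions are stationary. Let $N$ be its model, and let $a_{n,l}$ be the labels of $p_n$.

Let $M$ be a countable atomic model. Consider $n<\omega$, $i\le m_n$ and an elementary map $g$ from $A_n$ into an atomic elementary extension of $M$, such that
$$g[A_n^i]\subseteq M\quad\text{and}\quad g(a_{n,l})\notin pcl(M\cup g[A_n^l])\ \text{ for } i\le l<m_n.$$
By stationarity and induction on $l$, the type of $g[A_n^l]$ over $M$ is determined by $n$, $i$ and $g\restriction A_n^i$. So the set $S(M)$ of types over $M$ of tuples from the ranges of such maps is countable. The definition of $S(M)$ is invariant under isomorphisms. By Claim 15, every tuple from $N$ realizes a member of $S(N_\delta)$, for every $\delta$.

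Now let $Mb$ be atomic. We may assume that $M$ is a proper elementary submodel of $\mathfrak C$ and that $b$ is from $\mathfrak C$. By Observation 2(d), $tp(b/M)\in S(M)$. $\square$

**Proof of Theorem 5:** Assume (1). Then $\omega$-stability is Claim 10, and (2b) is Claim 9. Clause (2a) holds because there is an uncountable atomic model.

If (2c) fails for $M,B,a$, then Observation 2(c) gives an atomic model of size $\aleph_1$ in which $tp(a/B)$ has only countably many realizations. On the other hand, whenever $a'\notin pcl(B')$, every countable atomic model containing $B'$ has a countable atomic elementary extension with a new realization of $tp(a'/B')$. By bookkeeping, there is an atomic model of size $\aleph_1$ in which all such types over finite subsets have uncountably many realizations. These two models are not isomorphic, so (2c) holds.

Assume (2). By (2a) and Observation 2(c), there is an atomic model of size $\aleph_1$. Fix a stationary triple $(B,a,a)$, and let $q=tp(a/B)$. Let $M\prec N$ be atomic models, where $M$ is countable and contains $B$, and let $c\in N\setminus M$ realize $q$. By stationarity, $tp(c/M)$ does not depend on $N$ or $c$.

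We check that the isolated types are dense over $Mc$. Let $\psi(\bar y,c,B_1)$ have a solution $d$ in $N$, where $B\subseteq B_1\subseteq M$. Take a stationary extension $(B_2,c,cd)$ of $(B_1,c,cd)$, and choose $B_3\subseteq M$ with $B_3\equiv_{B_1}B_2$. The stationarity of $(B,a,a)$ gives $B_3c\equiv_{B_1}B_2c$. So there is $d'$ in $N$ with $B_3cd'\equiv_{B_1}B_2cd$. As $(B_3,c,cd')$ is stationary, the isolated type $tp(d'/B_3c)$ implies $tp(d'/Mc)$, and this type contains $\psi$. Consequently there is a prime model over $Mc$. It is unique up to isomorphism over $Mc$, and it can be found inside $N$.

Now let $N$ be any atomic model of size $\aleph_1$. We may assume that $\mathfrak C\prec N$. Enumerate $N$ in order type $\omega_1$, and define a continuous chain of countable $M_\alpha\prec N$ with $M_0=\mathfrak C$ as follows. Let $c_\alpha$ be the first realization of $q$ outside $M_\alpha$, which exists by (2c), and let $M_{\alpha+1}$ be prime over $M_\alpha c_\alpha$.

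The union $N'$ of the chain contains all realizations of $q$ in $N$. If $N'\neq N$, then a countable elementary submodel of the pair $(N,N')$ containing $B$ contradicts (2c). Thus $N'=N$. Any two chains of this form are isomorphic, by induction on $\alpha$, using the uniqueness of $tp(c_\alpha/M_\alpha)$ and of prime models. This proves (1). $\square$

**Proof of Corollary 6:** The relation $a\in pcl(B)$ is $\Pi^1_1$ in the elementary diagram of $\mathfrak C$. Relative to this relation and the diagram, (2a) and (2b) are arithmetical and (2c) is $\Pi^1_1$. By Theorem 5, the $\aleph_1$-categoricity of a complete sentence is therefore absolute for transitive models of a large enough finite fragment of $ZFC$.

Let $\varphi$ be arbitrary. By results of Keisler and Shelah, if $\varphi$ is $\aleph_1$-categorical, then its model of size $\aleph_1$ satisfies a complete sentence (see [Ba1, Section 6.3]). So $\varphi$ is $\aleph_1$-categorical iff it has a countably infinite model whose Scott sentence $\psi$ is $\aleph_1$-categorical and for which $\varphi\wedge\neg\psi$ has no uncountable model.

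By Keisler's completeness theorem for $L_{\omega_1,\omega}(Q)$ in [Ke], having an uncountable model is also absolute for such transitive models. Hence $\varphi$ is $\aleph_1$-categorical iff some countable transitive model of the fragment contains a witness to the above statement. This is a $\Sigma^1_2$ property of a code for $\varphi$, and Shoenfield's theorem applies. $\square$

## Open problems

Under $2^{\aleph_0}<2^{\aleph_1}$, the theorem of [Sh:87] needs only that there are few models of size $\aleph_1$. Our use of Observation 2(d) requires that there be just one.

**Problem 1:** Does $ZFC$ prove that a complete sentence with at least one, but fewer than $2^{\aleph_1}$, models of size $\aleph_1$ is $\omega$-stable?

The criterion in Theorem 5 quantifies over countable models.

**Problem 2:** Is the set of countable complete theories with a unique atomic model of size $\aleph_1$ Borel?
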